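\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{bigthm}{Theorem}
\renewcommand{\thebigthm}{\Alph{bigthm}}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}[proposition]{Lemma}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\Pb}{\mathbb P}
\newcommand{\cW}{\mathcal W}
\newcommand{\step}[1]{\smallskip\noindent\textsc{Step} #1.}

\begin{document}

\title[A devil's staircase of facets]{A Devil's Staircase of Facets for the Ising Crystal in Four and More Dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the Wulff crystal of the nearest neighbor Ising model on $\Z^d$, $d\ge4$, at a fixed low temperature. We prove that it has infinitely many facets: there is one for every rational normal with at least two vanishing coordinates. These facets cover a belt of the boundary up to a set of codimension at least one. In four dimensions the slope of the equator is a complete devil's staircase, and the widths of the facets decay exponentially in their Miller indices. Landau predicted such a picture for crystals with long range forces. Here it is produced by the entropic repulsion between steps alone.
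\end{abstract}

\maketitle

\section{Introduction}

At low temperature a large droplet of one Ising phase inside the other takes the shape of the Wulff crystal \cite{Bo,CP}. In three or more dimensions this convex body has facets orthogonal to the coordinate axes \cite{BEF,MS}, which reflect the rigidity of the Dobrushin interface \cite{D}. To our knowledge no other facet has been shown to exist, in any dimension.

Landau \cite{La} predicted that a crystal whose steps repel each other through long range forces has a facet for every rational normal. Its slope is then a devil's staircase, see \cite{Bu}. The rigorous counterparts of this prediction concern ground states of chains \cite{Au,BB} and minimizers of periodic variational problems \cite{Ma,CGN}. Short range lattice ferromagnets show nothing of the kind at zero temperature. Their crystals are polytopes \cite{CK}, and the Ising crystal is a cube.

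At positive temperature, fluctuations generate an effective interaction between steps, see \cite{FS}. In three dimensions the steps are wandering lines, and no further facets are expected. In four or more dimensions the steps can be rigid, and one may ask whether entropy alone builds Landau's staircase. The difficulty is that, at one fixed temperature, the signs of infinitely many exponentially small many-body effects have to be determined. An expansion to a finite order sees only finitely many of them. The problem of finding methods for such a gas of steps was posed in \cite{BEF}.

We answer the question affirmatively for all normals with two vanishing coordinates. We also show that the staircase is complete, so that no area is left for curved parts between these facets.

Our picture of a stack of steps draws on the work of Ioffe and Shlosman \cite{IS} on the growth of a three dimensional facet. They view the interface as an ordered stack of level lines and reduce its free energy to a deterministic problem with infinitely many transitions. To control the stack they sort the interactions into color classes and decouple them by the generalized H\"older inequality. This leaves a problem for two lines, in which entropic repulsion beats attraction, as in \cite{IST}. Our argument, one dimension higher, has analogues of both steps, with different proofs. The H\"older inequality is applied to traces, and the two-body estimate has to produce a strictly positive gain.

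The closest earlier result is due to Adhikari, Gheissari and Peled \cite{AGP}. They consider low temperature integer-valued height functions whose slope has two vanishing coordinates. They prove localization and exponential decay of correlations, and show that the steps are placed according to a rotation of the circle. Their tool is reflection positivity along the interface, which goes back to \cite{SV}. Our Section~\ref{sec:sheets} is an Ising counterpart of a part of that picture, and its H\"older bound is a form of the classical chessboard estimate \cite{FL}. The main theorems of \cite{AGP} describe Gibbs measures. The new content here is the singularity structure of the surface tension.

We borrow three further ideas. Uncrossing two minimizers in order to find a cusp, and deducing completeness from exponential locality, are zero temperature arguments from Aubry--Mather theory \cite{Au,Ma}. Exchanging two samples on clusters of disagreement comes from \cite{vdB} and from Sheffield's cluster swapping \cite{Sh}. Ordered two dimensional layers were used in \cite{EMZ} to carry a one dimensional pattern to positive temperature, for an interaction of infinite range.

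\section{The Model and the Results}

\subsection{The Model}
An edge is \emph{broken} in a configuration of $\pm$ spins if its endpoints carry different spins. For a finite set of sites $V$ and a configuration $\eta$ put
\[
Z^\eta_V=\sum_{\sigma=\eta\text{ off }V}e^{-\beta\,\#\{\text{broken edges meeting }V\}},
\qquad F^\eta_V=-\log\frac{Z_V^\eta}{Z_V^+}.
\]
Thus $\beta$ is twice the customary inverse temperature. If $V\subset V'$, and every edge broken in $\eta$ which meets $V'$ also meets $V$, then
\begin{equation}\label{mono}
F^\eta_V\ge F^\eta_{V'} .
\end{equation}
Indeed, this says that $\Pb^\eta_{V'}(\sigma=\eta\text{ off }V)\le\Pb^+_{V'}(\sigma=+\text{ off }V)$. It follows from FKG monotonicity and spin flip, by fixing one site at a time.

For a unit vector $\nu\in\R^d$ let $\eta(z)=+$ if $\nu\cdot z\le0$, and $\eta(z)=-$ otherwise. Let $V\subset\Z^d$ be a centered box with a base of side $L$ orthogonal to $\nu$ and of height $2M$. The surface tension is
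\begin{equation}\label{tau}
\tau(\nu)=\lim_{M\to\infty}\lim_{L\to\infty}L^{1-d}F^\eta_V .
\end{equation}
The limits exist and may be interchanged, and the positively homogeneous extension of $\tau$ to $\R^d$ is convex \cite{MMR}. The inner limit does not depend on the lateral boundary conditions. The function $\tau$ is the support function of the Wulff crystal
\[
\cW=\{p\in\R^d:\ p\cdot\nu\le\tau(\nu)\text{ for all }\nu\}.
\]
A \emph{facet} is a face of $\cW$ of dimension $d-1$.

We fix $d\ge4$, put $k=d-2$ and write $\R^d=\R^k\times\R^2$. Let
\[
\tau_0(n)=\tau(n,0),\qquad \cW_0=\{p\in\R^k:\ p\cdot n\le\tau_0(n)\text{ for all }n\in\R^k\}.
\]
By symmetry $\cW_0$ is both a projection and the equatorial section of $\cW$.

\subsection{Heuristics and statement of the main result}
We regard $\Z^d$ as a stack of \emph{sheets} $\{a\}\times\Z^2$, $a\in\Z^k$. A ground state interface with normal $(n,0)$ gives one sign to each sheet, and all monotone assignments have the same energy. Fluctuations lift this degeneracy. A spike which crosses a terrace of width $\ell$ has weight about $e^{-4\beta\ell}$, and neighboring steps obstruct each other's spikes. The steps should therefore spread out as evenly as they can, and for rational $n$ they should form a periodic pattern.

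A small further tilt inserts rare defects into this pattern. These are secondary steps, which go up or down according to the sign of the tilt. There is a facet with normal $(n,0)$ when an up step and a down step together have a strictly positive cost.

Call an integer vector \emph{primitive} if its coordinates have no common divisor.

\begin{bigthm}\label{A}
For every $d\ge4$ there are $\beta_0,C<\infty$ such that the following holds for every $\beta\ge\beta_0$.

\noindent{\bf A1.} For every primitive $n\in\Z^{d-2}$ the crystal $\cW$ has a facet with outer normal $(n,0,0)$. This facet contains a $(d-1)$-dimensional ball of radius $e^{-C\beta|n|}$.

\noindent{\bf A2.} Let $\mathbb D\subset\R^2$ be the closed centered disc of radius $\beta/8$. Then
\[
\cW\cap(\R^{d-2}\times\mathbb D)=\cW_0\times\mathbb D .
\]
The facets from {\bf A1} cover the belt $\partial\cW_0\times\mathbb D$ except for a set $\mathcal N\times\mathbb D$, where $\mathcal N$ has Hausdorff dimension at most $d-4$.
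\end{bigthm}

The threshold $\beta_0$ does not depend on $n$, and by symmetry any two coordinates may be the vanishing ones. We prove nothing about normals with fewer than two vanishing coordinates.

\subsection{Structure of the paper}
Section~\ref{sec:var} reduces Theorem~\ref{A} to three estimates on $\tau$, and describes the case $d=4$ in more detail in Theorem~\ref{B}. Section~\ref{sec:sheets} develops the low temperature description of stacks of sheets. Two of the estimates are proved in Section~\ref{sec:proofs}. The remaining one, on the cost of a pair of secondary steps, is proved in Section~\ref{sec:two}.

\subsection{Some notation}
We write $|\cdot|$ for the Euclidean norm and for cardinality, and $B_R=\{a\in\Z^k:|a|_1\le R\}$. Unless stated otherwise, $c,C>0$ depend only on $d$. Throughout, $\beta\ge\beta_0(d)$ is large.

\section{The variational problem}\label{sec:var}

\subsection{Three estimates on the surface tension}
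For an integer $R\ge1$ the hyperplanes $v^\perp$, $v\in B_{2R}\setminus\{0\}$, cut $\R^k$ into closed polyhedral cones. Let $\mathcal F_R$ consist of these cones and all their faces.

\begin{proposition}\label{P1}
For every $R\ge1$ there is a function $\tau_R$ on $\R^k$, linear on each cone of $\mathcal F_R$, such that $|\tau_0(n)-\tau_R(n)|\le e^{-\beta R/10}|n|$ for all $n$.
\end{proposition}

\begin{proposition}\label{P2}
$\tau(n,y)\ge\tau_0(n)+\beta|y|/8$ for all $n\in\R^k$ and $y\in\R^2$.
\end{proposition}

\begin{proposition}\label{P3}
Let $n,m$ be two vectors of a basis of $\Z^k$, and let $m_\perp$ be the component of $m$ orthogonal to $n$. Then
\[
\lim_{N\to\infty}\big[\tau_0(Nn+m)+\tau_0(Nn-m)-2N\tau_0(n)\big]\ge e^{-C\beta|n|}\,|m_\perp| .
\]
\end{proposition}

\subsection{Existence of facets}
Proposition~\ref{P2} says that $\cW\supset\cW_0\times\mathbb D$. Since $\cW\subset\cW_0\times\R^2$, the identity in {\bf A2} follows.

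Let $\cW_0(n)$ be the face of $\cW_0$ with outer normal $n$. The directional derivative of $\tau_0$ at $n$ is the support function of this face. So the limit in Proposition~\ref{P3} is the oscillation of $p\cdot m_\perp$ over $p\in\cW_0(n)$.

For a fixed primitive $n$, the admissible vectors $m_\perp$ are the primitive vectors of a lattice in $n^\perp$, and their directions are dense. Hence $\cW_0(n)$ has width at least $e^{-C\beta|n|}$ in every direction of $n^\perp$. A convex body of minimal width $w$ contains a ball of radius $cw$. The face of $\cW$ with normal $(n,0)$ contains $\cW_0(n)\times\mathbb D$, and {\bf A1} follows.

\subsection{Completeness}
Let $\mathcal N$ be the set of points of $\partial\cW_0$ which lie on no face $\cW_0(n)$ with $n$ primitive. We have to show that $\dim\mathcal N\le k-2$. In this subsection constants may depend on $\beta$. Put $\epsilon_R=e^{-\beta R/(10k)}$, and let $\Sigma^i_R$ be the union of the cones of $\mathcal F_R$ of dimension at most $i$.

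Take $p\in\mathcal N$ and a unit outer normal $\nu$ at $p$. It is not proportional to an integer vector. We claim that ${\rm dist}(\nu,\Sigma^1_R)>\epsilon_R$ for infinitely many $R$. Indeed, the rays of $\mathcal F_R$ are spanned by integer vectors of length at most $(2R)^{k-1}$. Distinct rays therefore make an angle of at least $(2R)^{-2(k-1)}$. Also $\Sigma^1_R\subset\Sigma^1_{R+1}$. If the claim failed, the ray nearest to $\nu$ would be the same for all large $R$, and it would contain $\nu$.

For a large $R$ as in the claim, let $i$ be the least index with ${\rm dist}(\nu,\Sigma^i_R)\le\epsilon_R^i$. Then $2\le i\le k$. There is a point $\nu'$ in an $i$-dimensional cone $\mathcal K$ such that $|\nu-\nu'|\le\epsilon_R^i$. Its distance from the relative boundary of $\mathcal K$ is at least $t=\epsilon_R^{i-1}/2$. Let $\lambda$ be the linear form which equals $\tau_R$ on $\mathcal K$. For every unit vector $e$ in the span of $\mathcal K$, Proposition~\ref{P1} gives
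\[
p\cdot(\nu'+te)\le\tau_0(\nu'+te)\le\lambda(\nu'+te)+C\epsilon_R^k .
\]
Since $p\cdot\nu=\tau_0(\nu)$, we also have $p\cdot\nu'\ge\lambda(\nu')-C\epsilon_R^i$. Subtracting, and doing the same for $-e$, we get $|p\cdot e-\lambda(e)|\le C\epsilon_R$.

Thus $p$ is within $C\epsilon_R$ of an affine subspace of dimension at most $k-2$ which depends only on $\mathcal K$ and $R$. There are at most $CR^C$ cones. So there are sets $\mathcal N_R$, each a union of at most $CR^C\epsilon_R^{-(k-2)}$ balls of radius $\epsilon_R$, such that $\mathcal N\subset\limsup\mathcal N_R$. The series $\sum_RR^C\epsilon_R^{\alpha-(k-2)}$ converges for every $\alpha>k-2$. Hence $\dim\mathcal N\le k-2$, which completes the deduction of Theorem~\ref{A}.

\subsection{The staircase in four dimensions}

\begin{bigthm}\label{B}
Let $d=4$ and $\beta\ge\beta_0$. The upper boundary of $\cW_0$ is the graph of a concave function whose derivative is continuous and takes every rational value on an interval of positive length. The complement of these intervals has Hausdorff dimension zero. If $\lambda_v$ is the length of the edge $\cW_0(v)$, then
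\[
\tau(n_1,n_2,0,0)=\frac14\sum_{v\in\Z^2\text{ primitive}}\frac{\lambda_v}{|v|}\,|n_1v_2-n_2v_1| ,
\]
and $e^{-C\beta|v|}\le\lambda_v\le e^{-c\beta|v|}$ whenever $|v|_1\ge3$.
\end{bigthm}

\begin{proof}
The intervals, the dimension and the lower bound on $\lambda_v$ were obtained above. A monotone function which takes all rational values has no jumps. The total variation of $p\cdot n$ along $\partial\cW_0$ equals $4\tau_0(n)$, and $\mathcal N$ has zero length. This gives the formula.

For the upper bound take $R=\lceil|v|_1/2\rceil-1\ge|v|_1/4$. No nonzero vector of $B_{2R}$ is orthogonal to $v$. So $\tau_R$ is linear on the disc of radius $t=1/(2R)$ around $v$. For a unit vector $e\perp v$, convexity and Proposition~\ref{P1} give
\[
\lambda_v\le\frac{\tau_0(v+te)+\tau_0(v-te)-2\tau_0(v)}t\le CR|v|e^{-\beta R/10}\le e^{-c\beta|v|}. \qedhere
\]
\end{proof}

\section{Low temperature sheets}\label{sec:sheets}

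\subsection{Stacks}
A \emph{stack} consists of a graph $G$ of degree at most $2k$, a finite set $S$ of its vertices, and signs $\eta$ on $G\setminus S$. It defines an Ising model on $G\times\Z^2$ in which each sheet $a\notin S$ is \emph{frozen} to the value $\eta(a)$. Edges inside a sheet are called \emph{flat}. We give them a coupling $J\ge\beta$, while all other edges keep the coupling $\beta$. In Lemma~\ref{holder} and in the proof of Lemma~\ref{profile} we also allow a magnetic field which is constant on each sheet.

Let $p^\eta_S=\lim|D|^{-1}\log Z^\eta_{S\times D}$ along growing squares $D\subset\Z^2$. This pressure does not depend on the boundary condition over $\partial D$. Put $f_S=p^+_S-p_S^\eta$.

We use the following standard facts, see \cite[Chapters 3 and 6]{FV}. The maximal and minimal Gibbs states are $\Z^2$-ergodic, and are monotone in the fields and boundary conditions. The pressure is convex in each field and coupling, and every $\Z^2$-invariant Gibbs state provides a tangent to it. The maximal state is right continuous in a uniform field. The Gibbs state is unique when the pressure is differentiable in that field.

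The main example is the \emph{slab} $(n,\Lambda,M)$. Here $n\in\Z^k$ is primitive, $\Lambda$ is a subgroup of finite index $I$ in $\Gamma_n=\Z^k\cap n^\perp$, and $M\ge|n|_\infty$ is an integer. We set
\[
G=\Z^k/\Lambda,\qquad S=\{a:-M<n\cdot a\le M\},\qquad
\omega_n(a)=\begin{cases}+,&n\cdot a\le0,\\-,&n\cdot a\ge1,\end{cases}
\]
and $\eta=\omega_n$. Each \emph{row} $\{n\cdot a=j\}$ consists of $I$ sheets. Let $\rho(\Lambda)$ be the largest $R$ such that $B_R$ projects injectively to $G$. We always assume $\rho(\Lambda)\ge1$. Since $\Gamma_n$ has covolume $|n|$, definition \eqref{tau} gives, for $J=\beta$ and $\Lambda=K\Gamma_n$,
\begin{equation}\label{slab}
\tau_0(n)=\lim_{M\to\infty}\lim_{K\to\infty}f_S/I .
\end{equation}

\subsection{Color classes and the H\"older bound}
Put $\delta=(e^J-1)^{-1/2}$. The next bound holds jointly in all sheets, however they interact.

\begin{lemma}\label{holder}
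Consider any stack, with $\Z^2$ replaced by a rectangular torus. For every set $E$ of flat edges,
\begin{equation}\label{peierls}
\Pb(\text{all edges of $E$ are broken})\le\delta^{|E|}.
\end{equation}
\end{lemma}

\begin{proof}
Color the flat edges by their direction. One of the two classes contains at least half of $E$, and we discard the other. Cut the system into the $L$ slices orthogonal to the chosen direction.

Let $A\ge0$ be the diagonal matrix of the weights inside one slice. It contains all the interactions between sheets, and it is the same for every slice. Consecutive slices are coupled by the positive definite matrix $Q=\bigotimes_z(1+e^{-J}X_z)$, where $X_z$ flips the spin at the site $z$ of a slice. With $T=Q^{1/2}AQ^{1/2}\ge0$, the partition function is ${\rm Tr}\,T^L$.

Let $E_t$ be the set of retained edges between the slices $t$ and $t+1$. Requiring them to be broken replaces $Q$ by $Q^{1/2}U_tQ^{1/2}$, where
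\[
U_t=\prod_{z\in E_t}e^{-J}X_z(1+e^{-J}X_z)^{-1},\qquad\|U_t\|=\delta^{2|E_t|}.
\]
The generalized H\"older inequality for Schatten norms gives
\[
{\rm Tr}\prod_{t=1}^L(TU_t)\le\prod_{t=1}^L\|TU_t\|_L\le\delta^{2\sum_t|E_t|}\,{\rm Tr}\,T^L.\qedhere
\]
\end{proof}

\subsection{Rigid states and absence of long wrong paths}
A \emph{profile} is a map $\omega:G\to\{\pm\}$. A site $(a,x)$ is \emph{wrong} if its spin differs from $\omega(a)$. An \emph{island} is a connected component of wrong sites inside one sheet.

\smallskip\noindent\textbf{Definition.} A probability measure on spins on $G\times\Z^2$ is \emph{rigid with profile $\omega$} if it satisfies \eqref{peierls} and all islands are almost surely finite.

\smallskip
The outer contour of a finite island is a dual circuit of broken edges. So a given site lies in an island with contour of length at least $\ell$ with probability at most $(C\delta)^\ell$. In particular, rigidity with a given profile is preserved under weak limits. The product of two rigid measures is rigid on the disjoint union of their graphs.

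\begin{lemma}\label{paths}
Let the graph of a rigid measure contain two disjoint copies of a graph $W$. Let $z\in W\times\Z^2$ and $R\ge1$. Consider paths in $W\times\Z^2$ each site of which is wrong in at least one of the copies. The probability that such a path leads from $z$ to graph distance $R$ is at most $e^{-JR/4}$.
\end{lemma}

\begin{proof}
From the islands which cover the path extract a chain of distinct islands. The first contains $z$, the last contains the end of the path, and consecutive ones overlap or are adjacent in $W\times\Z^2$. The lengths $\ell_i$ of their outer contours add up to at least $R$.

The contours are edge disjoint, since a broken flat edge has exactly one wrong endpoint. Given the previous contour, there are at most $C\ell_{i-1}^2\ell_i3^{\ell_i}$ choices for the next one. So there are at most $C^\ell$ sequences of contours of total length $\ell$. By \eqref{peierls} the probability is at most $\sum_{\ell\ge R}(C\delta)^\ell\le e^{-JR/4}$.
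\end{proof}

Let $E_\mu(a)$ be the expected number of broken edges among the two flat edges which leave $(a,0)$ in the positive directions.

\begin{lemma}\label{local}
Let $\mu,\mu'$ be rigid Gibbs states of two stacks with the same $J$. Suppose that the balls of radius $R\ge1$ around the sheets $a$ and $a'$ are isomorphic as rooted graphs, with the same frozen sheets and the same profile. Then $|E_\mu(a)-E_{\mu'}(a')|\le Ce^{-JR/8}$.
\end{lemma}

\begin{proof}
For $R=1$ use $E_\mu\le2\delta$. Otherwise take independent samples and identify the two balls. Consider the connected clusters of sites where the samples differ, and keep those which meet the three sites involved in $E_\mu(a)$.

If these clusters stay at distance less than $R$ from $(a,0)$, exchange the samples on them. The samples agree on all neighbors of the clusters. So, by the DLR equations, this involution preserves the product measure. It interchanges the two observables.

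A site where the samples differ is wrong in one of them. By Lemma~\ref{paths} the remaining event has probability at most $3e^{-J(R-1)/4}$.
\end{proof}

\subsection{The profile of a tilted interface}

\begin{lemma}\label{profile}
Every stack with $\eta=+$ has a $\Z^2$-invariant Gibbs state $\mu^+$ which is rigid with profile $+$. Every slab $(n,\Lambda,M)$ has a $\Z^2$-invariant Gibbs state $\mu^n$ which is rigid with profile $\omega_n$.
\end{lemma}

\begin{proof}
\step1 We show that the maximal state of any stack, in any field, is rigid, and that its profile is the sign of its magnetization.

Add a uniform field $u>0$, and let $\mu_u$ be a limit point of the torus measures. It is a Gibbs state which satisfies \eqref{peierls}. The Gibbs state is unique at some point of $(0,u)$, so $\mu^{\max}_0\le\mu_u\le\mu_u^{\max}$ stochastically. Letting $u\downarrow0$, we find that $\mu_0^{\max}$ satisfies \eqref{peierls}.

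Consequently, almost surely, no sheet contains an infinite dual path of broken edges, and each site is surrounded by only finitely many broken circuits. So exactly one sign has an infinite component in each sheet. By ergodicity this sign is deterministic. A site carries the other sign with probability less than $1/2$. This proves the claim. For $\eta=+$ and zero field the magnetization is non-negative, which gives $\mu^+$.

\step2 In the slab apply the field $h\omega_n$ with $h>0$. Let $\overline m(j)$ and $\underline m(j)$ be the magnetizations in row $j$ in the maximal and minimal states. Choose $w\in\Z^k$ with $n\cdot w=1$. The map $a\mapsto w-a$ combined with spin flip is a symmetry, so
\[
\underline m(j)=-\overline m(1-j).
\]
Translating the system by $w$ amounts to three operations. The field in row $1$ is raised from $-h$ to $h$, row $1-M$ is frozen to $+$, and row $M+1$ is released from $-$. Each of them increases the extremal states. Hence $\overline m$ is non-increasing.

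Now perform only the first operation. The pressure is convex in the field of row $1$, so afterwards the magnetization of this row is at least $\overline m(1)$ even in the minimal state. The other two operations increase it further, to $\underline m(0)$. Therefore
\[
\overline m(1)\le\underline m(0)=-\overline m(1).
\]
It follows that $\overline m(j)\le0$ for $j\ge1$, and that $\overline m(j)\ge\underline m(j)=-\overline m(1-j)\ge0$ for $j\le0$. By Step 1 the maximal state is rigid with profile $\omega_n$. Let $\mu^n$ be a limit point of these states as $h\downarrow0$.
\end{proof}

\section{Proofs of Propositions~\ref{P1} and~\ref{P2}}\label{sec:proofs}

\subsection{Surface tension}
Let $H=\{b\in\Z^k:n\cdot b\le t\}$, with $n$ primitive and $t\in\Z$. Seen from a sheet $a$ in row $-t$, the profile $\omega_n$ equals $+$ exactly on $H$. By Lemma~\ref{local} the limit
\[
g_J(H)=\lim_{M,\rho(\Lambda)\to\infty}\big(E_{\mu^n}(a)-E_{\mu^+}(a)\big)
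\]
exists, where $\mu^+$ is taken on the same $G$ and $S$. Put $g_J(\emptyset)=g_J(\Z^k)=0$. Since $E_\mu$ is invariant under spin flip, the same lemma gives, for all these sets and $R\ge1$,
\begin{equation}\label{gloc}
|g_J(H)-g_J(H')|\le Ce^{-JR/8}\qquad\text{if }H\cap B_R=H'\cap B_R .
\end{equation}
Lemma~\ref{local} also shows that $E_{\mu^n}(a)$ does not depend on the limit point chosen as $h\downarrow0$. So these quantities are measurable in $J$. Since $|g_J|\le2\delta$, we may define $g=\int_\beta^\infty g_J\,dJ$.

\begin{lemma}\label{formula}
For every nonzero $n\in\mathbb Q^k$,
\begin{equation}\label{form}
\tau_0(n)=\beta|n|_1-\int_\R g\big(\{b:n\cdot b\le t\}\big)\,dt .
\end{equation}
For a slab $(n,\Lambda,M)$ at $J=\beta$, and $1\le R\le\rho(\Lambda)$ with $2R|n|_\infty<M$,
\begin{equation}\label{finite}
|f_S/I-\tau_0(n)|\le CMe^{-\beta R/8}.
\end{equation}
\end{lemma}

\begin{proof}
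By homogeneity we may assume that $n$ is primitive. The integral in \eqref{form} is then a sum over $t\in\Z$.

By \eqref{peierls} the $J$-derivatives of the torus pressures are at most $2|S|\delta$ in absolute value. So, as $J\to\infty$, the pressures converge to those of the model in which every sheet is constant. Hence $f_S$ tends to $\beta$ times the least number of broken edges of $G$. There are $I|n_i|$ lines in direction $i$ which go from the $+$ side to the $-$ side. The profile $\omega_n$ breaks one edge on each of them, and no other edges. The least number is therefore $I|n|_1$. Integrating the derivative of $f_S$ in $J$, we get
\[
\frac{f_S}I\Big|_{J=\beta}=\beta|n|_1-\int_\beta^\infty\frac1I\sum_{a\in S}\big(E_{\mu^n}(a)-E_{\mu^+}(a)\big)\,dJ .
\]

We compare the term of a sheet $a$ in row $-t$ with $g_J(\{n\cdot b\le t\})$. If $|t|\le M/2$, the ball of radius $R$ around $a$ contains no frozen sheet. The difference is then at most $Ce^{-JR/8}$ by Lemma~\ref{local}. If $|t|>M/2$, the profile is constant on this ball. Comparing $\mu^n$ with $\mu^+$ or with its spin flip, we see that both quantities are at most $Ce^{-JR/8}$ in absolute value.

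By \eqref{gloc}, the values of $t$ which correspond to no row of $S$ contribute at most $C|n|_\infty e^{-JR/8}$ in total. This proves \eqref{finite} with the right hand side of \eqref{form} in place of $\tau_0(n)$. Now \eqref{form} follows from \eqref{slab}.
\end{proof}

\subsection{Proof of Proposition~\ref{P1}}
If $P\subset B_R$ is the trace of a rational half-space, choose one such half-space $H$ and put $g^R(P)=g(H)$. For $P=\emptyset$ and $P=B_R$ put $g^R(P)=0$ instead. Define
\[
\tau_R(n)=\beta|n|_1-\int_\R g^R\big(\{b\in B_R:n\cdot b\le t\}\big)\,dt .
\]
On a full-dimensional cone of $\mathcal F_R$ the norm $|n|_1$ is linear. Also, one enumeration $b_1,b_2,\dots$ of $B_R$ makes $n\cdot b_i$ non-decreasing for all $n$ in the cone. The integral then equals $\sum_ig^R(\{b_1,\dots,b_i\})\,n\cdot(b_{i+1}-b_i)$, which is linear in $n$.

For rational $n$ compare this with \eqref{form}, using \eqref{gloc}. The range $|t|\le R|n|_\infty$ gives an error of at most $CR|n|e^{-\beta R/8}$. For each $R'\ge R$, the range $R'|n|_\infty<|t|\le(R'+1)|n|_\infty$ gives at most $C|n|e^{-\beta R'/8}$. The sum is at most $e^{-\beta R/10}|n|$. By continuity the bound holds for all $n$. \qed

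\subsection{Proof of Proposition~\ref{P2}}
By symmetry and convexity, $\tau(n,y_1,y_2)\ge\tau(n,\max_i|y_i|,0)$. By homogeneity and continuity it is enough to show that
\begin{equation}\label{flat}
\tau(n,y,0)\ge\tau_0(n)+\beta y/5
\end{equation}
for primitive $n$ and rational $y>0$.

Take $J=\beta$ and a slab $(n,K\Gamma_n,M)$ for which $\ell=2M/y$ is an integer. Let $V=S\times\{0<x_1<\ell\}\times(\Z/L\Z)$. Let $\eta=+$ where $n\cdot a+yx_1\le M$, and $\eta=-$ elsewhere. The boundary condition of $V$ is then $\omega_n$ on the frozen sheets, $+$ at $x_1=0$, and $-$ at $x_1=\ell$. We send $L$, $K$ and $M$ to infinity, in this order.

\step1 By \eqref{mono}, $F^\eta_V$ can only increase when $V$ is replaced by its part within a large fixed distance of the plane $n\cdot a+yx_1=M$. This piece of the plane has area $I\ell L\,|(n,y,0)|$. So \eqref{tau} gives
\begin{equation}\label{up}
\limsup\frac{F^\eta_V}{I\ell L}\le\tau(n,y,0).
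\end{equation}

\step2 Consider the slab over the torus $\Z/2\ell\Z\times\Z/L\Z$. Let $Z^n_{\rm per}$ and $Z^+_{\rm per}$ be its partition functions with frozen signs $\omega_n$ and $+$. Let $\mathcal B$ be the event that all free spins are $+$ at $x_1=0$ and $-$ at $x_1=\ell$. Let $\mathcal B^+$ be the event that they are $+$ in both slices. Accounting for the edges broken inside the two slices, we have
\[
(Z^\eta_V)^2=e^{2\beta I|n|_1L}Z^n_{\rm per}\,\Pb^n_{\rm per}(\mathcal B),\qquad
(Z^+_V)^2=Z^+_{\rm per}\,\Pb^+_{\rm per}(\mathcal B^+).
\]
By FKG, $\Pb^+_{\rm per}(\mathcal B^+)\ge2^{-2|S|L}$. On $\mathcal B$ every free sheet contains a broken dual circuit which winds in the $x_2$ direction. So Lemma~\ref{holder} gives $\Pb^n_{\rm per}(\mathcal B)\le(C\ell(3\delta)^L)^{|S|}$.

The transfer matrix $T\ge0$ in the $x_1$ direction has size $2^{|S|L}$. Hence, for both boundary conditions, $\|T\|^{2\ell}\le Z_{\rm per}\le2^{|S|L}\|T\|^{2\ell}$. Moreover $L^{-1}\log\|T\|$ tends to the pressure. Altogether,
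\[
2F^\eta_V\ge2\ell Lf_S+(\beta/2-C)|S|L-2\beta I|n|_1L-o(L).
\]
Divide by $2I\ell L$ and use $|S|=2MI=yI\ell$. By \eqref{slab} and \eqref{up} we get $\tau(n,y,0)\ge\tau_0(n)+(\beta/4-C)y$, which implies \eqref{flat}. \qed

\section{Two interacting steps}\label{sec:two}

We now prove Proposition~\ref{P3}. We take one slab with a secondary up step and one with a secondary down step, and splice them into a single stack. The two steps annihilate, and we show that the pressure strictly increases.

Here $J=\beta$, and $n,m$ are fixed. The integer $N$ is a large multiple of $4$, and $o_N$ denotes quantities which tend to zero as $N\to\infty$ and do not depend on the size $L$ of the sheets. Terms $O(L)$ may depend on all other parameters.

\subsection{Three stacks}
Write $s=m\cdot a$ and $j=n\cdot a$. The map $a\mapsto(s,j)$ sends $\Z^k$ onto $\Z^2$. Let $\Gamma_0$ be its kernel, and let $v,w$ be preimages of $(1,0)$ and $(0,1)$. Put $M=N^2+N/2$ and
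\begin{align*}
n'&=Nn+m,&\Lambda'&=N\Gamma_0\oplus\Z(Nv-w),\\
n''&=Nn-m,&\Lambda''&=N\Gamma_0\oplus\Z(Nv+w).
\end{align*}
Both vectors are primitive, and both subgroups have index $N^{k-2}$.

The first stack is the slab $(n',\Lambda',M)$. The second is the slab $(n'',\Lambda'',M)$ translated by $v$. Their free sheets are
\[
S'=\{-M<Nj+s\le M\},\qquad S''=\{-M<Nj-s+1\le M\}.
\]
Their profiles $\omega',\omega''$ equal $+$ where $Nj+s\le0$ and where $Nj-s+1\le0$, respectively.

In the region $|s|\le N/4$ the two stacks have the same frozen sheets, with the same signs. Their free sheets in this region form two copies of the \emph{window}
\[
W=\{a\in\Z^k/N\Gamma_0:\ |s|\le N/4,\ |j|\le N\}.
\]
On $W$ the two profiles agree outside the row $j=0$. In that row
\begin{equation}\label{cross}
(\omega',\omega'')=(+,-)\ \text{ for }s\le0,\qquad(\omega',\omega'')=(-,+)\ \text{ for }s\ge1 .
\end{equation}

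Cut both graphs along the edges which cross $s=-N/4-1/2$. Each becomes a copy of the strip $\{-N/4\le s<3N/4\}\subset\Z^k/N\Gamma_0$. Rejoin the cut edges crosswise, so that the right end of each strip is attached to the left end of the other. Equivalently, translate the second strip by $Nv-w$ and close up by $(Nv-w)+(Nv+w)=2Nv$.

The resulting \emph{spliced stack} has graph $\Z^k/\Lambda^*$, where $\Lambda^*=N\Gamma_0\oplus\Z(2Nv)$ has index $2N^{k-1}$ in $\Gamma_n$. Its set $S^*$ of free sheets contains $\{|j|\le N-2\}$ and is contained in $\{|j|\le N+2\}$. Its frozen signs are given by $\omega_n$.

The radii $\rho(\Lambda')$, $\rho(\Lambda'')$, $\rho(\Lambda^*)$ grow linearly in $N$. So \eqref{finite} applies, with $R$ proportional to $N$, to the first two stacks and to the slab $(n,\Lambda^*,N+3)$. Comparing the latter with $S^*$ by \eqref{mono}, we get
\begin{equation}\label{three}
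f_{S'}+f_{S''}-f_{S^*}\le N^{k-2}\big[\tau_0(n')+\tau_0(n'')-2N\tau_0(n)\big]+o_N .
\end{equation}
Proposition~\ref{P3} therefore follows from the two bounds
\begin{align}
p^+_{S^*}&\le p^+_{S'}+p^+_{S''}+o_N,\label{plus}\\
p^{\omega_n}_{S^*}&\ge p^{\omega'}_{S'}+p^{\omega''}_{S''}+e^{-C\beta|n|}|m_\perp|N^{k-2}-o_N.\label{gain}
\end{align}

\subsection{The exchange identity}
Replace $\Z^2$ by $D=[-L,L]^2\cap\Z^2$, with free boundary conditions. Let $Z'Z''$ and $\Pb$ refer to the first two stacks taken independently. Let $Z^*$ and $\Pb^*$ refer to the spliced stack. In this subsection the frozen signs may be either the ones above or all $+$.

Both systems live on the same sites. Both contain two copies of $W\times D$, whose spins we call $\sigma'$ and $\sigma''$. The \emph{type} of $z\in W\times D$ is $(\sigma'(z)-\sigma''(z))/2\in\{0,\pm1\}$. For every edge of $W\times D$ toss an independent coin with success probability $1-e^{-2\beta}$. The edge is \emph{open} if its coin succeeds and its endpoints have the same nonzero type. From now on a configuration consists of the spins and the set of open edges.

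Put $b=|m|_\infty$. The \emph{left margin} consists of the sites of $W\times D$ with $s<-N/4+b$, and the \emph{right margin} of those with $s>N/4-b$. Let $P\subset W\times D$ contain the left margin and avoid the right one. Let $\mathcal D_P$ be the event that no open path joins $P$ to the right margin. Let $\Phi_P$ exchange $\sigma'$ and $\sigma''$ on $P$ and on all open clusters which meet $P$, keeping the set of open edges. It is an involution of $\mathcal D_P$.

\begin{lemma}\label{swap}
For every event $\mathcal E\subset\mathcal D_P$ we have $Z'Z''\,\Pb(\mathcal E)=Z^*\,\Pb^*(\Phi_P\mathcal E)$.
\end{lemma}

\begin{proof}
We compare the weights edge by edge, treating the two copies of an edge together.

Consider first an edge of $W\times D$. If one endpoint has type $0$, its weight is unaffected by an exchange at either endpoint. If both types are nonzero and the edge is closed, its weight is $e^{-2\beta}$ whether or not the types agree. An open edge has weight $1-e^{-2\beta}$, and its endpoints are exchanged together.

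Edges to a frozen sheet with $|s|\le N/4$ see the same frozen spin in both copies. Nothing changes on the right margin. The whole left margin is exchanged, which exactly compensates for the crosswise rejoining.
\end{proof}

\subsection{Removing rare connections}
The marginal over $D$ of any Gibbs state of a stack is within a factor $e^{O(L)}$ of the measure with free boundary conditions. So we may use the rigid states of Lemma~\ref{profile} to bound probabilities from below.

Put $R=\lfloor N/(8b)\rfloor$. Call a site in either margin \emph{bad} if a path in $W\times D$ of sites wrong in at least one copy leads from it to distance $R$. By Lemma~\ref{paths} the expected number of bad sites in a rigid state is at most $|W||D|e^{-\beta R/4}$. So with probability at least $9/10$ there are at most $o_N|D|$ of them.

Let $\mathcal C$ be the event that all edges at bad sites are closed. Badness depends only on the spins. Given spins with at most $o_N|D|$ bad sites, and given the states of all edges which do not touch the margins,
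\begin{equation}\label{close}
\text{$\mathcal C$ has conditional probability at least }e^{-o_N|D|}.
\end{equation}

\begin{proof}[Proof of \eqref{plus}]
Take all frozen signs $+$, let $P$ be the left margin, and use the state $\mu^+$ of the spliced stack. Every site of nonzero type is wrong in one copy. So $\mathcal C\subset\mathcal D_P$. By Lemma~\ref{swap} and \eqref{close},
\[
Z'Z''\ge Z^*\,\Pb^*(\mathcal D_P)\ge Z^*e^{-o_N|D|-O(L)}.
\]
Take logarithms, divide by $|D|$ and let $L\to\infty$.
\end{proof}

\subsection{Entropic repulsion}
By \eqref{cross}, the row $j=0$ consists mostly of type $+1$ on the left and of type $-1$ on the right. Opposite types cannot be joined by an open path. After the exchange both halves have type $-1$, and keeping them apart has a cost proportional to $|D|$. This cost is the gain in \eqref{gain}.

\begin{proof}[Proof of \eqref{gain}]
\step1 (Bridges.) We have $\sum_{i<i'}(n_im_{i'}-n_{i'}m_i)^2=|n|^2|m_\perp|^2$. So for some $i\ne i'$ the vector $u=n_ie_{i'}-n_{i'}e_i$ satisfies
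\[
n\cdot u=0,\qquad r:=m\cdot u\ge|m_\perp|/k .
\]
There is a self-avoiding lattice path $\pi$ from $0$ to $u$, of length between $2$ and $|n|_1+2$, with $j>0$ at all interior vertices. If $n_in_{i'}\ne0$, make first the steps which raise $j$ and then those which lower it. Otherwise make one step which raises $j$, move along $u$, and step back.

There are $rN^{k-2}$ sheets $a\in W$ with $j=0$ and $-r<s\le0$. For each of them $a+u$ has $j=0$ and $s\ge1$. Choose greedily a set $A$ of such sheets for which the paths $a+\pi$ are pairwise disjoint and
\begin{equation}\label{sizeA}
|A|\ge rN^{k-2}/(|n|_1+3)^2 .
\end{equation}
For large $N$ these paths are self-avoiding, lie in $W$ and are far from the margins. The \emph{bridge} of $(a,x)\in A\times D$ is the path $(a+\pi)\times\{x\}$.

\step2 (A likely event for the separate stacks.) We work with the product of the rigid states with profiles $\omega'$ and $\omega''$. Call $a\in A$ \emph{proper} if $(a,0)$ has type $+1$ and $(a+u,0)$ has type $-1$. Call $(a,x)$ \emph{linked} if $x$ is joined to $0$ by an open path inside each of the two sheets $a$ and $a+u$.

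We claim that, for each $(a,x)$, with probability at least $9/10$ the sheet $a$ is proper and $(a,x)$ is linked. By \eqref{cross} and rigidity, $a$ fails to be proper with probability at most $C\delta$. Suppose that $a$ is proper and $(a,x)$ is not linked. Then in one of the two sheets there is a minimal edge cut of $D$ between $0$ and $x$, each edge of which is broken in one of the copies or has a failed coin. By \eqref{peierls}, a given cut of $\ell$ edges has this property with probability at most $(3\delta)^\ell$.

Such a cut is a dual circuit, or a dual path with both ends on the boundary of $D$. One of its sides has diameter at most $C\ell$, so it passes within $C\ell$ of $0$ or $x$. There are therefore at most $C^\ell$ cuts of size $\ell$, and the claim follows.

By Markov's inequality, with probability at least $4/5$ at least half of the pairs in $A\times D$ are linked and have $a$ proper. For $A_0\subset A$ let $\mathcal E$ be the event that
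\begin{itemize}
\item the set of proper sheets is $A_0$,
\item at least $|A||D|/2$ pairs in $A_0\times D$ are linked,
\item $\mathcal C$ occurs.
\end{itemize}
There are $2^{|A|}$ sets $A_0$, a number independent of $L$. So the bound on the number of bad sites and \eqref{close} allow us to fix $A_0$ such that
\begin{equation}\label{likely}
\Pb(\mathcal E)\ge e^{-o_N|D|-O(L)} .
\end{equation}

\step3 (The exchange.) Let $P$ be the union of the left margin and $A_0\times\{0\}$, and suppose that $\mathcal E$ occurs.

For $s\ge1$ we have $\omega'\le\omega''$, so every site of type $+1$ there is wrong in one copy. Sites within distance $R$ of the right margin have $s\ge1$. Hence an open path of type $+1$ from the right margin to $\{s\le0\}$ would start at a bad site, which $\mathcal C$ excludes. In the same way no open path of type $-1$ joins the left margin to $\{s\ge1\}$.

The set $P$ lies in $\{s\le0\}$, and its sites of type $-1$ are in the left margin. It follows that $\mathcal E\subset\mathcal D_P$, and that no site $(a+u,0)$ with $a\in A_0$ is joined to $P$. Therefore every configuration in $\Phi_P\mathcal E$ has the following properties:
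\begin{enumerate}
\item[(i)] for each $a\in A_0$ both $(a,0)$ and $(a+u,0)$ have type $-1$;
\item[(ii)] at least $|A||D|/2$ pairs in $A_0\times D$ are linked;
\item[(iii)] for no $a\in A_0$ is $(a,0)$ joined to $(a+u,0)$ by an open path.
\end{enumerate}

\step4 (An unlikely event for the spliced stack.) Call a bridge \emph{complete} if all its edges are open. By (iii), no linked pair in $A_0\times D$ has a complete bridge.

Under $\Pb^*$, condition on the spins in the row $j=0$ of both windows and on the states of the flat edges in this row. This determines whether (i) and (ii) hold, and which pairs are linked. Assume that they hold, and take a linked pair in $A_0\times D$. Both ends of its bridge have type $-1$.

Condition further on all spins outside the interior of this bridge, and on the edges of all the other bridges. No conditioned edge touches the interior of this bridge, so its interior spins have their usual conditional Gibbs law. Each of them takes a prescribed value with conditional probability at least $(1+e^{2d\beta})^{-1}$. If all interior sites have type $-1$, each edge of the bridge is open with probability $1-e^{-2\beta}$. So the bridge is complete with conditional probability at least $q=e^{-C\beta|n|}$. Examining the bridges one at a time, we obtain
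\begin{equation}\label{unlikely}
\Pb^*(\Phi_P\mathcal E)\le(1-q)^{|A||D|/2}.
\end{equation}

Lemma~\ref{swap}, \eqref{likely} and \eqref{unlikely} give
\[
\log\frac{Z^*}{Z'Z''}\ge\frac{q|A|}2\,|D|-o_N|D|-O(L).
\]
Divide by $|D|$, let $L\to\infty$ and use \eqref{sizeA}. This proves \eqref{gain}.
\end{proof}

Together, \eqref{three}, \eqref{plus} and \eqref{gain} prove Proposition~\ref{P3}. This completes the proofs of Theorems~\ref{A} and~\ref{B}.

\end{document}
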